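\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vdeg}{V^*_{\operatorname{degen}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
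\DeclareMathOperator{\id}{id}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Uniform and optimal Gowers norm control of diophantine inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Walker proved that the weighted number of solutions to a non-degenerate system of $m$ real linear inequalities is controlled by a Gowers norm of any one of the weights, up to an error term that depends on diophantine properties of the coefficients. We show that the normalised count is at most a constant times the $U^{m+1}$ norm, with no error term and no diophantine hypothesis. Both the degree and the linear dependence are best possible.

We then determine, for every individual system and every variable, the least degree of a Gowers norm that gives control. For almost every system it is given by the criterion of Gowers and Wolf for equations. In general it is not: for algebraic coefficients it depends on all the Galois conjugates of the system. At this optimal degree no polynomial bound, nor any other prescribed rate, is valid for all real systems.
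\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be a real $m$-by-$d$ matrix and let $\eps>0$. We are concerned with counting the integer solutions of the \emph{diophantine inequality}
\[ \Vert Lx\Vert_\infty\leq\eps,\qquad x\in\{1,\dots,N\}^d, \]
when each variable carries an arbitrary bounded weight. Walker \cite{Wa20} showed that such counts are governed by the Gowers norms of the weights. His theorem leaves two questions open. Does the arithmetic nature of the entries of $L$ really affect the quality of the estimate? And which Gowers norm is the right one?

We answer both. The arithmetic of $L$ is irrelevant once the degree of the norm is high enough, but it decides how low the degree can be taken. The precise statements are in Section \ref{sec:main}, and the following two special cases give their flavour.

\begin{Corollary}[Irrational progressions]\label{cor:ap}
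Let $\theta_1,\dots,\theta_m\in[-C,C]$, and suppose that any two of the numbers $0,1,\theta_1,\dots,\theta_m$ differ by at least $c>0$. Then for every $N$ and all $1$-bounded functions $f_1,\dots,f_{m+2}$ supported on $\{1,\dots,N\}$,
\[ \Big|\frac1{N^2}\sum_{x,h\in\Z}f_1(x)f_2(x+h)\prod_{i=1}^m f_{i+2}([x+\theta_ih])\Big|\ll_{c,C}\min_j\Vert f_j\Vert_{U^{m+1}[N]}, \]
where $[\,\cdot\,]$ denotes the nearest integer.
\end{Corollary}

The $\theta_i$ may depend on $N$ in any way. Since the M\"obius function is Gowers uniform \cite{GT12b,GTZ12}, the M\"obius orthogonality of \cite[Corollary 1.1]{Wa20} therefore holds uniformly in the $\theta_i$.

\begin{Corollary}[Six variables]\label{cor:six}
Let $\theta>0$ and put $\zeta=1+3\theta$. The system
\begin{equation}\label{eq:six}
|x_{i+3}-x_i-\theta(x_1+x_2+x_3)|\leq1\qquad(i=1,2,3)
\end{equation}
is controlled by the $U^3$ norm. It is controlled by the $U^2$ norm unless $\zeta$ is an algebraic number conjugate to $\zeta^{-1}$, in which case it is not.
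\end{Corollary}

Thus Fourier uniformity is enough to count solutions to \eqref{eq:six} when $\zeta=2$, $\sqrt3$ or $\pi$, but not when $\zeta=2+\sqrt3$.

\subsection{Earlier results}
The Fourier-analytic approach to inequalities goes back to Davenport and Heilbronn \cite{DH46}. For $m$ generic linear inequalities it needs $2m+1$ variables (see the discussion in \cite{Wa20}). For linear \emph{equations} with integer coefficients, Green and Tao \cite{GT10} proved a Generalised von Neumann Theorem, in which the degree of the norm is set by the Cauchy--Schwarz complexity. Walker \cite{Wa20} extended this to inequalities, and we recall his estimate in \eqref{eq:walker} below. In \cite{Wa19} he applied his method to the primes, for matrices with algebraic entries.

For equations, the best possible degree is the subject of the true complexity problem. Suppose the solutions are parametrised by linear forms $\psi_1,\dots,\psi_d$. Gowers and Wolf \cite{GW10} conjectured that $U^{s+1}$ gives control exactly when $\psi_1^{s+1},\dots,\psi_d^{s+1}$ are linearly independent. Over the integers this was proved by Green and Tao \cite{GT10b} under a flag condition, and by Altman \cite{Al22,Al22b} in general. Manners \cite{Ma18,Ma21} obtained polynomial bounds over $\mathbb{F}_p^n$, with exponents depending on the coefficients.

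The six forms underlying \eqref{eq:six} have linearly independent squares for every $\theta>0$, so the Gowers--Wolf criterion is false for inequalities. The closest precedent is an example of Manners \cite[Theorem 1.7]{Ma18}. For large primes $p$ modulo which $2$ is a square, he found six forms with coefficients depending on $p$ which have independent squares but are not uniformly controlled by $U^2$. That example suggested looking at quadratic irrationals.

\subsection{Notation}
Throughout, $m\geq1$, $d\geq m+2$ and $n=d-m$. Implied constants may depend on the dimensions. We write $[N]=\{1,\dots,N\}$, $e(t)=e^{2\pi it}$, and $[x]=\lfloor x+\frac12\rfloor$, applied coordinatewise to vectors. Distances between vectors or matrices are measured in the supremum norm of the entries. Functions on $[N]$ are extended by zero, and $f$ is \emph{$1$-bounded} if $|f|\leq1$. With $\Delta_hf(x)=f(x)\overline{f(x+h)}$,
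\[ \Vert f\Vert_{U^k[N]}^{2^k}=\frac{\sum_{x,h_1,\dots,h_k\in\Z}\Delta_{h_1}\cdots\Delta_{h_k}f(x)}{\sum_{x,h_1,\dots,h_k\in\Z}\Delta_{h_1}\cdots\Delta_{h_k}1_{[N]}(x)}. \]
The denominator is $\asymp_kN^{k+1}$, and $\Vert f\Vert_{U^k[N]}\ll_k\Vert f\Vert_{U^{k+1}[N]}$. For continuous $\phi$ we define $\Vert\phi\Vert_{U^k[0,1]}$ in the same way, using integrals and the restriction of $\phi$ to $[0,1]$. It is the limit of $\Vert\phi(\cdot/N)\Vert_{U^k[N]}$. All tensor products are over $\Q$.

\section{The main theorems}\label{sec:main}

For a set $D\subset\R^m$ and functions $f_1,\dots,f_d:[N]\to\C$, put
\[ T^L_{D,N}(f_1,\dots,f_d)=\frac1{N^{n}}\sum_{\substack{x\in[N]^d\\ Lx\in D}}\ \prod_{j=1}^df_j(x_j). \]
An \emph{$\eps$-window} is a convex subset of a translate of $[-\eps,\eps]^m$. We always write $W=\ker L$.

\subsection{Non-degeneracy}
As in \cite{Wa20}, let $\Vdeg$ be the set of $m$-by-$d$ matrices whose row space contains a non-zero vector with at most two non-zero coordinates. We call $L$ \emph{non-degenerate} if it has rank $m$ and $L\notin\Vdeg$. Equivalently, $L$ still has rank $m$ after any two columns are deleted, which is an open condition. We call $L$ \emph{$(c,C)$-non-degenerate} if $\Vert L\Vert_\infty\leq C$ and $\dist(L,\Vdeg)\geq c$. Every compact set of non-degenerate matrices satisfies this for some $c,C>0$.

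Walker's main theorem \cite[Theorem 2.12]{Wa20} concerns $(c,C)$-non-degenerate $L$ that also satisfy a rank condition and a bound on their `rational complexity'. It states that there is some $s\leq d-2$ for which $\min_j\Vert f_j\Vert_{U^{s+1}[N]}\leq\rho$ implies
\begin{equation}\label{eq:walker}
T^L_{D,N}(f_1,\dots,f_d)\ll_{c,C,\eps}\rho^{\Omega(1)}+N^{-\Omega(1)}\rho^{-O(1)}A_L(\Omega_{c,C}(1),\rho)^{-1}.
\end{equation}
Here $A_L$ measures how nearly $L$ satisfies a new rational relation. It can be arbitrarily small, so that \eqref{eq:walker} may be vacuous when $L$ varies with $N$.

We record Cauchy--Schwarz complexity in the following form.

\begin{Definition}[Frames]
An \emph{$s$-frame at $j$} is a list $v^{(0)},\dots,v^{(s)}\in W$ such that $v^{(l)}_j=1$ for all $l$, and such that for each $i\neq j$ some $v^{(l)}_i$ is zero. Its \emph{size} is $\max_l\Vert v^{(l)}\Vert_\infty$.
\end{Definition}

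The normal form construction of \cite[Proposition 4.8]{Wa20} produces $s$-frames of bounded size for the value of $s$ used in the proof of \eqref{eq:walker}.

\subsection{Relations}
Let $R_r=\R\otimes\dots\otimes\R$, with $r$ factors. This is a commutative ring.

\begin{Definition}[Relations and true complexity]\label{def:rel}
Let $k_1,\dots,k_r$ be positive integers. A \emph{relation of type $(k_1,\dots,k_r)$} for $L$ is a tuple $(\xi_1,\dots,\xi_d)\in R_r^d$ such that
\begin{equation}\label{eq:rel}
\sum_{j=1}^d\xi_j\cdot\Big((x^{(1)}_j)^{k_1}\otimes\dots\otimes(x^{(r)}_j)^{k_r}\Big)=0\qquad\text{for all }x^{(1)},\dots,x^{(r)}\in W.
\end{equation}
Its \emph{degree} is $k_1+\dots+k_r$. We let $s_j(L)$ be the largest degree of a relation with $\xi_j\neq0$, or $0$ if there is none.
\end{Definition}

Relations with $r=1$ are the linear dependences between powers considered by Gowers and Wolf. If $L$ is non-degenerate then $s_j(L)\leq m$ (see Appendix \ref{app:alg}). The invariant is easy to compute in the main cases. For subspaces of $\C^d$, let $W_1\cdots W_k$ denote the span of the coordinatewise products $w_1\cdots w_k$ with $w_i\in W_i$.

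\begin{Proposition}\label{prop:compute}
Let $L$ be non-degenerate.
\begin{enumerate}
\item Suppose the entries of $L$ lie in a number field $K$, and for an embedding $\sigma:K\to\C$ let $W_\sigma=\ker\sigma(L)\subset\C^d$. Then $s_j(L)\leq s$ if and only if the standard basis vector $e_j$ lies in $W_{\sigma_1}\cdots W_{\sigma_{s+1}}$ for all embeddings $\sigma_1,\dots,\sigma_{s+1}$.
\item Suppose the entries of $L$ are algebraically independent. Then $s_j(L)$ is the least $s$ with $\binom{n+s}{s+1}\geq d$.
\end{enumerate}
\end{Proposition}

\subsection{The main theorem and its converses}

\begin{Theorem}[Main Theorem]\label{thm:main}
Let $L$ be $(c,C)$-non-degenerate, let $D$ be an $\eps$-window, let $N\geq1$, and let $f_1,\dots,f_d:[N]\to\C$ be $1$-bounded. Then
\begin{equation}\label{eq:main}
|T^L_{D,N}(f_1,\dots,f_d)|\ll_{c,C}(1+\eps)^m\min_j\Vert f_j\Vert_{U^{m+1}[N]}.
\end{equation}
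Moreover, if $1\leq s\leq m$ and there is an $s$-frame at $j$ of size at most $C$, then
\begin{equation}\label{eq:frame}
|T^L_{D,N}(f_1,\dots,f_d)|\ll_{c,C,\gamma}(1+\eps)^m\Vert f_j\Vert_{U^{s+1}[N]}^{\gamma}
\end{equation}
for every $\gamma\in(0,1]$ with $\gamma<2^{s+1}/(m(s+1)+1)$.
\end{Theorem}

Since $m\leq d-2$, this contains \eqref{eq:walker}. Corollary \ref{cor:ap} is the case in which $Lx$ has coordinates $x_{i+2}-(1-\theta_i)x_1-\theta_ix_2$ and $D=(-\frac12,\frac12]^m$.

We say that $U^{s+1}$ \emph{controls $L$ at $j$} if for every $\tau>0$ there is $\rho>0$ such that
\[ \Vert f_j\Vert_{U^{s+1}[N]}\leq\rho\quad\Longrightarrow\quad|T^L_{D,N}(f_1,\dots,f_d)|\leq\tau(1+\eps)^m \]
for all $N$, all $\eps$, all $\eps$-windows $D$ and all $1$-bounded $f_1,\dots,f_d$.

\begin{Theorem}[The optimal degree]\label{thm:true}
Let $L$ be a non-degenerate real matrix, let $j\in[d]$ and let $s\geq0$.
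\begin{enumerate}
\item If $s\geq s_j(L)$, then $U^{s+1}$ controls $L$ at $j$.
\item Suppose $s<s_j(L)$, and that $W$ contains a vector with all coordinates positive. Let $D=[-\eps,\eps]^m$, for any $\eps>0$. Then there is $\tau>0$ such that, for every $\rho>0$ and all large $N$, there are $1$-bounded $f_1,\dots,f_d$ with $\Vert f_j\Vert_{U^{s+1}[N]}\leq\rho$ and $|T^L_{D,N}(f_1,\dots,f_d)|\geq\tau$.
\end{enumerate}
\end{Theorem}

The positivity assumption in (2) says that the box $[N]^d$ contains $\gg N^n$ solutions, without which there is nothing to control. For rational $L$, the theorem gives the Gowers--Wolf criterion for each variable separately. By Proposition \ref{prop:compute}(2), almost every $L$ with $\binom{d-m}2\geq m$ is controlled by $U^2$. So about $m+\sqrt{2m}$ variables suffice for Fourier uniformity to give control, rather than $2m+1$.

No feature of \eqref{eq:main} can be improved in general.
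\begin{itemize}
\item The exponent $1$ is optimal, as one sees by scaling $f_1$.
\item The factor $(1+\eps)^m$ is attained by integer matrices and constant weights.
\item Distance from $\Vdeg$ is necessary, by \cite[Theorem 2.14]{Wa20}.
\item The norm $U^{m+1}$ cannot be replaced by $U^m$. When $d=m+2$, the $m$-th powers of $d$ linear forms in two variables are dependent, so Theorem \ref{thm:true}(2) applies. For larger $d$ one appends zero columns.
\end{itemize}

Theorem \ref{thm:true}(1), in contrast, is qualitative and is not uniform in $L$. Uniformity is impossible, because the exceptional $\theta$ in Corollary \ref{cor:six} are dense. A general rate is impossible too.

\begin{Theorem}[No rate at the optimal degree]\label{thm:norate}
Let $\kappa:(0,1]\to(0,\infty)$ satisfy $\kappa(\rho)\to0$ as $\rho\to0$. There is a transcendental $\theta>0$ with the following property. The system \eqref{eq:six} is controlled by $U^2$, but it is false that $\Vert f_1\Vert_{U^2[N]}\leq\rho$ implies
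\[ T^L_{[-1,1]^3,N}(f_1,\dots,f_6)\ll_\theta\kappa(\rho)+o_{\rho,\theta}(1)\qquad(N\to\infty) \]
for all $\rho$ and all $1$-bounded $f_1,\dots,f_6$.
\end{Theorem}

We do not know whether Theorem \ref{thm:true}(1) holds with a polynomial bound whenever $L$ is algebraic.

\subsection{The proof strategy}
The function $A_L$ enters \eqref{eq:walker} when the sharp cut-off $1_D$ is smoothed in $\R^m$. We never leave $\Z^d$ in the proof of Theorem \ref{thm:main}. Instead, Section \ref{sec:upper} shows that $1_D(Lx)$ has many almost-periods: for any $L$, a proportion about $\delta^m$ of the relevant lattice vectors are periods up to an error of about $\delta$. In Section \ref{sec:gvn} we split $1_D(Lx)$ into pieces, one for each scale $\delta$, and apply Cauchy--Schwarz along the almost-periods. Each piece gains a factor $\delta$ and loses a factor $\delta^{-(m(s+1)+1)/2^{s+1}}$. When $s=m$ the gain wins, and the scales can be summed.

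For Theorem \ref{thm:true}(1) we follow the scheme of \cite{GT10b}: replace the weights by nilsequences, and show that their joint orbit is invariant under a large subgroup of one factor. Like Altman \cite{Al22b}, we describe the orbit through the smallest rational subspaces containing its coefficients. We first pass to real variables (Section \ref{sec:transfer}). There, frequencies modulo bounded quantities form a real vector space, while rationality is tested by $\Q$-linear maps. This is how $R_r$ arises (Section \ref{sec:nil}). Section \ref{sec:constr} turns relations into counterexamples. Appendix \ref{app:nil} states the results on nilsequences that we quote, and Appendix \ref{app:alg} proves Proposition \ref{prop:compute} and Corollary \ref{cor:six}.

\section{Upper bounds}\label{sec:upper}

An $\eps$-window can be partitioned into $O((1+\eps)^m)$ convex sets of diameter at most $1$. Each of these can be replaced by the convex hull of its points of the form $Lx$ with $x\in[N]^d$. \emph{So in Sections \ref{sec:upper}--\ref{sec:nil} we assume that $D$ is a non-empty compact convex set of diameter at most $1$.}

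\begin{Lemma}[Rank matrices]\label{lem:rank}
Let $L$ be $(c,C)$-non-degenerate.
\begin{enumerate}
\item Given any two columns, $L$ has an $m$-by-$m$ submatrix that avoids them and has an inverse of norm $O_{c,C}(1)$.
\item Let $X,Y\geq1$ and $b\in\R^m$. There are $O_{c,C}(X^nY^m)$ points $x\in\Z^d$ with $\Vert x\Vert_\infty\leq X$ and $\Vert Lx-b\Vert_\infty\leq Y$. Of these, $O_{c,C}(X^{n-1}Y^m)$ have a given value of $x_1$.
\item For each $j$ there is an $m$-frame at $j$ of size $O_{c,C}(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If all the minors avoiding two given columns vanish, then some non-trivial combination of the rows is supported on those columns. Then $L$ lies in the closure of $\Vdeg$. So the largest such minor is non-zero on the compact set of $(c,C)$-non-degenerate matrices, which gives (1). For (2), take a submatrix avoiding the first column and fix the other $n$ variables.

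For (3) we argue as in \cite[Lemma 1.6]{GT10}. A submatrix from (1), with column set $I\not\ni j$, yields a bounded $v\in W$ with $v_j=1$ that is supported on $I\cup\{j\}$. Take one such vector, with column set $I_0$. Then take one more for each $i\in I_0$, with a column set that avoids $i$.
\end{proof}

For a compact symmetric convex set $S\subset\R^m$, define the set of boundary points
\[ E(S)=\{x\in\Z^d:\ Lx+S\text{ meets both }D\text{ and its complement}\}. \]
The next lemma exploits the fact that a line leaves a convex set only once.

\begin{Lemma}[Crossings]\label{lem:cross}
Let $\cH\subset\Z^d$ be finite, and suppose that $S\subset\conv(L\cH)$. For every finite $E'\subset E(S)$ and every real $J\geq1$,
\[ |E'|\leq\frac{2|\cH|}{J}\,\big|\{x+qh:\ x\in E',\ h\in\cH,\ q\in\Z,\ 0\leq q\leq J\}\big|. \]
\end{Lemma}

\begin{proof}
Let $x\in E'$. If $Lx\in D$, then $Lx+S\not\subset D$. If $Lx\notin D$, then $Lx\in D+S$, and strictly separating $Lx$ from $D$ shows that $Lx+S\not\subset D+S$. In either case convexity gives $D'\in\{D,D+S\}$ and $h\in\cH$ with
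\[ Lx\in D',\qquad L(x+h)\notin D'. \]
One pair $(D',h)$ serves for at least $|E'|/2|\cH|$ points $x$. By convexity again, these points lie in distinct cosets of $\Z h$, and $h\neq0$. So the corresponding points $x+qh$ are all distinct.
\end{proof}

\begin{Lemma}[Almost-periods]\label{lem:periods}
Let $\cK_0\subset\R^d$ be compact, convex and symmetric, and let $A\geq4d$. There are compact symmetric convex sets $\cK_0\supset\cK_1\supset\cdots$ such that, writing $E_k=E(L\cK_k)$, the following hold for all $k\geq0$.
\begin{enumerate}
\item Every finite $X\subset\Z^d$ with $X-X\subset\cK_0$ has a subset $X'$ with $X'-X'\subset\cK_k$ and $|X'|\geq(5A)^{-d^2-mk}|X|$.
\item For every bounded $\Omega\subset\R^d$ we have $|E_k\cap\Omega|\leq(C_0/A)^k\,|E_0\cap(\Omega+k\cK_0)|$, where $C_0=d^22^{d+4}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Given $\cK_k$, let $Z_k$ be the real span of $A^{-1}\cK_k\cap\Z^d$, and put
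\[ \cK_k'=\cK_k\cap Z_k,\qquad\cK_{k+1}=\{x\in\cK_k':\ Lx\in A^{-1}L\cK_k'\}. \]
If $\cK_k'\neq\cK_k$ then the dimension drops, so this happens for at most $d$ values of $k$.

(1) A compact symmetric convex set $\cK$ of dimension at most $r$ is covered by $(5A)^r$ translates of $\cK/2A$. Suppose that $X-X\subset\cK_k$. If $\cK_k'\neq\cK_k$, first pass to a proportion $(5A)^{-d}$ of $X$ whose differences lie in $A^{-1}\cK_k\cap\Z^d\subset\cK_k'$. In both cases we now have $X-X\subset\cK_k'$, so $LX$ lies in a translate of $L\cK_k'$. Pass to a proportion $(5A)^{-m}$ on which $L(X-X)\subset A^{-1}L\cK_k'$. Then $X-X\subset\cK_{k+1}$, and (1) follows by induction.

(2) Let $r=\dim Z_k$. If $r=0$ then $E_{k+1}$ is empty, so assume $r\geq1$. Choose $b_1,\dots,b_r\in\cK_k'$ spanning a parallelepiped of maximal volume. By Cramer's rule, $\cK_k'\subset\conv(\pm rb_1,\dots,\pm rb_r)$. Choose also a basis of $Z_k$ inside $A^{-1}\cK_k'\cap\Z^d$. Each point $\pm rb_i/A$ lies in a cell of the lattice generated by this basis, and the $2^r$ vertices of that cell lie in $2dA^{-1}\cK_k'$. These vertices form a set $\cH$ with
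\[ \cH\subset2dA^{-1}\cK_k\cap\Z^d,\qquad|\cH|\leq d2^{d+1},\qquad L\cK_{k+1}\subset A^{-1}L\cK_k'\subset\conv(L\cH). \]
Put $J=A/4d$. If $x\in E_{k+1}$, $h\in\cH$ and $0\leq q\leq J$, then $qh\in\frac12\cK_k$, so
\[ L(x+qh)+L\cK_k\supset Lx+\tfrac12L\cK_k\supset Lx+L\cK_{k+1}. \]
Hence $x+qh\in E_k$. Lemma \ref{lem:cross} now gives $|E_{k+1}\cap\Omega|\leq(C_0/A)|E_k\cap(\Omega+\cK_0)|$, and we iterate.
\end{proof}

\section{A Generalised von Neumann Theorem}\label{sec:gvn}

In this section we prove Theorem \ref{thm:main}. Let $B_0,\dots,B_s$ be finite non-empty sets. The \emph{box norm} of $g:B_0\times\dots\times B_s\to\C$ is defined by
\[ \Vert g\Vert_\Box^{2^{s+1}}=\E_{b^{(0)},b^{(1)}\in\prod B_l}\prod_{\omega\in\{0,1\}^{s+1}}\mathcal{C}^{|\omega|}g(b_0^{(\omega_0)},\dots,b_s^{(\omega_s)}), \]
where $\mathcal C$ is complex conjugation. If each $g_l$ is $1$-bounded and independent of the $l$-th variable, then $s+1$ applications of Cauchy--Schwarz give
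\begin{equation}\label{eq:box}
|\E\,g\,g_0\cdots g_s|\leq\Vert g\Vert_\Box
\end{equation}
(see \cite[Appendix B]{GT10}). We need to compare box norms with Gowers norms. Positivity arguments of this kind are familiar from work on polynomial progressions, such as \cite{Pe20}.

\begin{Lemma}\label{lem:box}
Let $s\geq1$, let $B_0,\dots,B_s\subset\Z$ be finite and non-empty, and let $f:[N]\to\C$. Let $\beta(y)$ be the box norm of $(b_0,\dots,b_s)\mapsto f(y+b_0+\dots+b_s)$. Then
\[ \sum_{y\in\Z}\beta(y)^{2^{s+1}}\ll_s\frac{N^{s+2}}{|B_0|\cdots|B_s|}\Vert f\Vert_{U^{s+1}[N]}^{2^{s+1}}. \]
\end{Lemma}

\begin{proof}
Let $\nu_l$ be the distribution of the difference of two independent random elements of $B_l$. The left-hand side equals
\[ \sum_{y,a_0,\dots,a_s}\nu_0(a_0)\cdots\nu_s(a_s)\,\Delta_{a_0}\cdots\Delta_{a_s}f(y). \]
Each $\nu_l$ is non-negative, positive definite and at most $1/|B_l|$. For any $l'$, the sum over $y$ and $a_{l'}$ alone is non-negative, by positive definiteness. Taking $l'\neq l$, we see that replacing $\nu_l$ by the constant $1/|B_l|$ does not decrease the total. This constant is again non-negative and positive definite, so we may do this for every $l$ in turn.
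\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $m(m+1)+1<2^{m+1}$ for all $m\geq1$. So, by Lemma \ref{lem:rank}(3), \eqref{eq:main} is the case $s=m$, $\gamma=1$ of \eqref{eq:frame}. To prove \eqref{eq:frame} we take $j=1$, let $v^{(0)},\dots,v^{(s)}$ be the frame, and put
\[ \rho=\Vert f_1\Vert_{U^{s+1}[N]},\qquad p=2^{s+1},\qquad\vartheta=\frac{m(s+1)+1}{p}. \]
We may assume $\rho>0$. Implied constants may depend on $c$, $C$ and a large parameter $A$, but the constants $C_2,C_3$ below depend only on $d$.

\smallskip
\noindent\textbf{Averaging operators.} Let $X_l=\{[tv^{(l)}]:t\in[N]\}$. For a suitable $C_1=O_C(1)$, the set
\[ \cK_0=\{x\in\R^d:\ \Vert x\Vert_\infty\leq C_1N,\ \Vert Lx\Vert_\infty\leq C_1\} \]
contains every $X_l-X_l$. Apply Lemma \ref{lem:periods}, and translate each resulting subset of $X_l$ by one of its own elements. This gives sets $B_{l,k}\subset\cK_k\cap\Z^d$ with $|B_{l,k}|\gg(5A)^{-mk}N$. The elements of $B_{l,k}$ have distinct first coordinates, and they vanish in every coordinate in which $v^{(l)}$ vanishes. Define commuting operators by
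\[ M_ku(x)=\E_{h_0\in B_{0,k},\dots,h_s\in B_{s,k}}\,u(x-h_0-\dots-h_s). \]
Let $u_0(x)=1_D(Lx)$ and $u_{k+1}=(1-M_k)u_k$. For every $k_0\geq0$ we have
\begin{equation}\label{eq:decomp}
u_0=\sum_{k<k_0}M_ku_k+u_{k_0}.
\end{equation}

\smallskip
\noindent\textbf{The size of $u_k$.} Let $\Omega=[N]^d+(s+1)\cK_0$, and let $U_k(y)$ be the sum of $|u_k(x)|$ over $x\in\Omega\cap\Z^d$ with $x_1=y$. We claim that
\begin{equation}\label{eq:U}
\max_yU_k(y)\ll C_2^kN^{n-1},\qquad\sum_yU_k(y)\ll C_2^kA^{-k}N^n.
\end{equation}
We have $|u_k|\leq2^k$, and $Lx$ is within $O(k+1)$ of $D$ on the support of $u_k$. So Lemma \ref{lem:rank}(2) gives the first bound, and the second when $k=0$.

Now let $k\geq1$. If $h\in\cK_{k-1}\cap\Z^d$ and $u_0(x)\neq u_0(x-h)$, then $x\in E_{k-1}$. Apply the factor $1-M_{k-1}$ to $u_0$ first, and telescope over its $s+1$ shifts. Each of the other $k-1$ factors costs at most a factor $2$ and a shift in $(s+1)\cK_0$. Hence
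\[ \sum_yU_k(y)\leq2^{k-1}(s+1)\,|E_{k-1}\cap(\Omega+k(s+1)\cK_0)|\ll2^k(C_0/A)^{k-1}k^nN^n, \]
by Lemmas \ref{lem:periods}(2) and \ref{lem:rank}(2). This proves \eqref{eq:U}.

\smallskip
\noindent\textbf{One scale.} Write $\Lambda(u)=N^{-n}\sum_xu(x)\prod_if_i(x_i)$, so that the quantity to be bounded is $\Lambda(u_0)$. Then
\[ \Lambda(M_ku_k)=N^{-n}\sum_{x\in\Omega\cap\Z^d}u_k(x)\ \E_{h_0,\dots,h_s}\prod_{i=1}^df_i\big((x+h_0+\dots+h_s)_i\big). \]
By the definition of a frame, each factor with $i\neq1$ is independent of some $h_l$. So by \eqref{eq:box} the inner average has modulus at most $\beta(x_1)$, where $\beta$ is as in Lemma \ref{lem:box} for $f_1$ and the first coordinates of the sets $B_{l,k}$. That lemma gives $\sum_y\beta(y)^p\ll(5A)^{mk(s+1)}N\rho^p$. By H\"older's inequality and \eqref{eq:U},
\[ |\Lambda(M_ku_k)|\leq N^{-n}\Big(\sum_yU_k(y)\Big)^{1-1/p}\Big(\max_yU_k(y)\sum_y\beta(y)^p\Big)^{1/p}\ll C_3^kA^{k(\vartheta-1)}\rho, \]
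for some $C_3\geq C_2$.

\smallskip
\noindent\textbf{Summing the scales.} Given $\iota\in(0,1)$, choose $A\geq 4d$ with $A^\iota\geq2C_3$. By \eqref{eq:decomp} and \eqref{eq:U},
\[ |\Lambda(u_0)|\ll\rho\sum_{k<k_0}2^{-k}A^{k(\vartheta-1+\iota)}+A^{-k_0(1-\iota)}. \]
If $\vartheta<1$, take $\iota=1-\vartheta$ and let $k_0\to\infty$. This gives $|\Lambda(u_0)|\ll\rho$. If $\vartheta\geq1$, take $k_0$ with $A^{k_0\vartheta}\asymp1/\rho$. This gives $|\Lambda(u_0)|\ll\rho^{(1-\iota)/\vartheta}$, which suffices for small $\iota$, since $\gamma<1/\vartheta$.
\end{proof}

\section{Transfer from $\Z$ to $\R$}\label{sec:transfer}

From now on $L$ is a fixed non-degenerate matrix. We adapt the fattening device of \cite[Section 6]{Wa20} to sharp cut-offs. For $0<\eta<\frac12$ put $\chi_\eta(u)=\max(0,1-|u|/\eta)$, and for $f:[N]\to\C$ put
\[ \widetilde f(t)=\sum_{x\in[N]}f(x)\chi_\eta(t-x). \]

\begin{Lemma}\label{lem:transfer}
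For every $\delta\in(0,1)$ there are $\eta\in(0,\frac12)$ and $N_0$, depending only on $L$ and $\delta$, such that for $N\geq N_0$ and $1$-bounded $f_1,\dots,f_d$,
\[ |T^L_{D,N}(f_1,\dots,f_d)|\ll_L\delta+\eta^{-d}\max_{a\in[\frac12,N+\frac12]^d}\Big|\frac1{N^n}\int_W\prod_{j=1}^d\widetilde f_j(a_j+x_j)\,dx\Big|. \]
\end{Lemma}

\begin{proof}
The span of $\{Lh:h\in\Z^d,\ \Vert Lh\Vert_\infty\leq\delta'\}$ equals a fixed subspace $Y$ for all sufficiently small $\delta'$. Choose $h_1,\dots,h_r\in\Z^d$ with $\Vert Lh_i\Vert_\infty\leq\delta$ such that the $Lh_i$ form a basis of $Y$. Put $\cH=\{0,\pm h_1,\dots,\pm h_r\}$ and $S=\conv(L\cH)$. Then $S$ is a neighbourhood of $0$ in $Y$. So we may choose $\eta$ with $L\Z^d\cap L[-2\eta,2\eta]^d\subset S$.

Let $D'=(D\cap L\Z^d)+L[-\eta,\eta]^d$. Then
\begin{equation}\label{eq:fat}
\eta^{-d}\int_{\R^d}1_{D'}(Ly)\prod_j\widetilde f_j(y_j)\,dy=\sum_{x\in[N]^d}w(x)\prod_jf_j(x_j),
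\end{equation}
where $w(x)=\eta^{-d}\int1_{D'}(Lx+Lu)\prod_j\chi_\eta(u_j)\,du\in[0,1]$. If $Lx\in D$ then $w(x)=1$. If $Lx\notin D$ and $w(x)\neq0$, then $x\in E(S)$, by the choice of $\eta$.

Apply Lemma \ref{lem:cross} with $E'=E(S)\cap[N]^d$ and $J=1/\delta$. For large $N$ the points $x+qh$ lie in $[-2N,2N]^d$, and their images under $L$ are within $2$ of $D$. So $|E'|\ll_L\delta N^n$, and \eqref{eq:fat} equals $N^n(T^L_{D,N}(f_1,\dots,f_d)+O_L(\delta))$.

Finally, write $y=a+x$ in \eqref{eq:fat}, with $a\in W^\perp$ and $x\in W$. The $a$ with $La\in D'$ form a set of measure $O_L(1)$. The integral over $W$ depends only on the coset $a+W$, and vanishes unless this coset meets $[\frac12,N+\frac12]^d$.
\end{proof}

\section{Nilsequences and true complexity}\label{sec:nil}

In this section we prove Theorem \ref{thm:true}(1), using the language of Appendix \ref{app:nil}. In particular $\sR$ is an ultrapower of $\R$, its bounded elements form the ring $\cO$, and $\fg$ denotes a nilpotent Lie algebra over $\Q$.

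Fix a \emph{real} vector subspace $H\subset\sR$ with
\[ \sR=\cO\oplus H. \]
For a polynomial $P$ with coefficients in $\fg\otimes H$, let $\fg(P)$ be the smallest subalgebra $\fh\subset\fg$ such that all these coefficients lie in $\fh\otimes H$. It is generated by the elements $(\id\otimes\ell)(p)$, where $p$ is a coefficient of $P$ and $\ell:H\to\Q$ is $\Q$-linear. A subalgebra $\fh$ determines a subgroup $G_\fh=\exp(\fh\otimes\R)$, and a subnilmanifold $X_\fh=G_\fh/(G_\fh\cap\Gamma)$ of $G/\Gamma$ carrying a Haar probability measure.

The first two lemmas are a real-variable form of the factorisation theorem of \cite{GT12a}.

\begin{Lemma}[Factorisation]\label{lem:fact}
Let $\Phi$ be a $1$-bounded nilsequence. There are a nilmanifold $G/\Gamma$, a continuous $1$-bounded $F:\R\times G/\Gamma\to\C$, and $P\in\fg\otimes H[t]$ with $P(0)=0$ and $\fg(P)=\fg$, such that $\Phi(t)-F(t,\exp(P(t))\Gamma)$ is infinitesimal for all $|t|\leq1$.
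\end{Lemma}

\begin{proof}
Let $\Phi(t)=F_0(g(t)\Gamma)$. Write $g(0)=b\gamma$, with $b$ bounded and $\gamma\in{}^*\Gamma$, and put $g_1(t)=b^{-1}g(t)\gamma^{-1}$. Then $g_1(0)$ is the identity. We claim that $g_1=\exp(Q)\exp(P)$ with $Q\in\fg\otimes t\cO[t]$ and $P\in\fg\otimes tH[t]$.

Indeed, suppose that $g_1=\exp(Q)\exp(P)\exp(R)$, where $R\in\fg^i\otimes t\,\sR[t]$ and $\fg^i$ is the $i$-th term of the lower central series. Split $R=R'+R''$ according to $\sR=\cO\oplus H$. Since $\fg^i$ is central modulo $\fg^{i+1}$, replacing $(Q,P)$ by $(Q+R',P+R'')$ gives a factorisation of the same kind with $i+1$ in place of $i$. The claim follows by induction.

Now put $F(t,z)=F_0(\st(b)\exp((\st Q)(t))z)$, where $\st Q$ is taken coefficientwise, and restrict $F$ to $\R\times X_{\fg(P)}$.
\end{proof}

\begin{Lemma}[Equidistribution]\label{lem:equi}
Let $P\in\fg\otimes H[x_1,\dots,x_r]$ satisfy $P(0)=0$, and put $\fh=\fg(P)$. For every compact convex $\Omega\subset\R^r$ and continuous $F:\R^r\times G/\Gamma\to\C$,
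\[ \st\int_\Omega F(x,\exp(P(x))\Gamma)\,dx=\int_\Omega\int_{X_\fh}F(x,z)\,dz\,dx. \]
\end{Lemma}

\begin{proof}
We may assume that $\fh=\fg$. By uniform continuity, we may also assume that $F$ is independent of $x$ and that $\Omega=x_0+[0,\lambda]^r$ is a cube. Choose an unbounded integer $M$ so large that all coefficients of $P/M$ are infinitesimal, and that the Riemann sum over the points $x_0+\lambda k/M$, $k\in[M]^r$, is infinitesimally close to the integral.

If the lemma fails, then (N3) gives a non-zero homomorphism $\alpha:\fg\to\Q$ such that
\[ \alpha(P(x_0+\lambda k/M))=\sum_\beta p_\beta\binom k\beta,\qquad\dist(p_\beta,{}^*\Z)=O(M^{-|\beta|})\quad(\beta\neq0). \]
These $p_\beta$ are infinitesimal, so in fact $p_\beta=O(M^{-|\beta|})$. Hence $\alpha(P(x))-\alpha(P(x_0))$ is bounded on $\Omega$, and the non-constant coefficients of $\alpha(P)$ lie in $\cO$. They also lie in $H$, so $\alpha(P)=0$. Thus $\fg(P)\subset\ker\alpha$, a contradiction.
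\end{proof}

The next proposition is where relations appear.

\begin{Proposition}\label{prop:nil}
Let $s\geq\max(1,s_1(L))$. Let $\Phi_1,\dots,\Phi_d$ be $1$-bounded nilsequences, and let $J_1,\dots,J_d\subset[-1,1]$ be closed intervals. Then there is a $1$-bounded nilsequence $\Psi$ of degree at most $s$ such that
\[ \Big|\st\int_W\prod_{j=1}^d1_{J_j}(x_j)\Phi_j(x_j)\,dx\Big|^2\ll_L\Big|\st\int_{J_1}\Phi_1(t)\overline{\Psi(t)}\,dt\Big|. \]
\end{Proposition}

\begin{proof}
Apply Lemma \ref{lem:fact} to each $\Phi_j$, obtaining $G_j/\Gamma_j$, $F_j$ and $P_j(t)=\sum_{k\geq1}P_{j,k}t^k$, with $P_{j,k}\in\fg_j\otimes H$. On $W$, with any real linear coordinates, consider
\[ P(x)=(P_1(x_1),\dots,P_d(x_d)). \]
Because $H$ is a real vector space, $P$ has coefficients in $(\bigoplus_j\fg_j)\otimes H$. Let $\fh\subset\bigoplus_j\fg_j$ be the subalgebra that it generates in the sense above. The homogeneous parts of $P$, evaluated at real points, lie in $\fh\otimes H$. Hence
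\begin{equation}\label{eq:gens}
\big((\id\otimes\ell)(x_j^kP_{j,k})\big)_{j=1}^d\in\fh\qquad\text{for all }x\in W,\ k\geq1\text{ and $\Q$-linear }\ell:H\to\Q.
\end{equation}

Call the elements $(\id\otimes\ell)(P_{1,k})$ of $\fg_1$ \emph{generators of weight $k$}. Write $w(y_1,\dots,y_r)=[y_1,[y_2,\dots,[y_{r-1},y_r]\dots]]$, with $w(y)=y$. Let $\ff_k$ be the span of all brackets $w(y_1,\dots,y_r)$ of generators whose total weight is at least $k$. Then $\ff_1=\fg_1$, and $\ff_k=0$ for large $k$. The Jacobi identity gives $[\ff_k,\ff_{k'}]\subset\ff_{k+k'}$, and clearly $P_{1,k}\in\ff_k\otimes H$. We claim that
\begin{equation}\label{eq:contain}
\ff_{s+1}\oplus0\oplus\dots\oplus0\subset\fh.
\end{equation}

Let $\varphi=(\varphi_1,\dots,\varphi_d)$ be a $\Q$-linear functional on $\bigoplus_j\fg_j$ that vanishes on $\fh$. Let $k_1+\dots+k_r\geq s+1$. Regard $\varphi_j\circ w$ as a linear map $\fg_j^{\otimes r}\to\Q$, and contract it with $P_{j,k_1}\otimes\dots\otimes P_{j,k_r}$ to obtain $\xi_j\in H^{\otimes r}$. Take $r$ elements of the form \eqref{eq:gens}, with data $(x^{(i)},k_i,\ell_i)$. Their bracket lies in $\fh$, so it is killed by $\varphi$. Written out, this says that
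\[ (\ell_1\otimes\dots\otimes\ell_r)\Big(\sum_{j=1}^d\big((x^{(1)}_j)^{k_1}\otimes\dots\otimes(x^{(r)}_j)^{k_r}\big)\cdot\xi_j\Big)=0. \]
The functionals $\ell_1\otimes\dots\otimes\ell_r$ separate points, so the inner sum is zero. A real basis of $H$ shows that $H^{\otimes r}$ is a free $R_r$-module. Each coordinate of $(\xi_1,\dots,\xi_d)$ is therefore a relation of degree greater than $s_1(L)$, and so $\xi_1=0$. This means that $\varphi_1$ kills every bracket of generators of weights $k_1,\dots,k_r$. Hence $\varphi_1$ vanishes on $\ff_{s+1}$, which proves \eqref{eq:contain}.

Let $G'=\exp(\ff_{s+1}\otimes\R)$, a rational normal subgroup of $G_1$. Let $F^\flat(t,\cdot)$ be the average of $F_1(t,\cdot)$ over the fibres of $G_1/\Gamma_1\to G_1/G'\Gamma_1$. For $|t|\leq1$ put $\Psi(t)=F^\flat(t,\exp(P_1(t))\Gamma_1)$. We may modify $F^\flat$ for $|t|>1$ so that it has period $4$ in $t$. Then $\Psi$ is a $1$-bounded nilsequence on $(\R/4\Z)\times(G_1/G'\Gamma_1)$. It has degree at most $s$, by the filtration $(\ff_k)$ and because $s\geq1$.

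By \eqref{eq:contain}, $G'\times\{1\}\times\dots\times\{1\}$ is a rational normal subgroup of $G_\fh$. Integrating first over its orbits, we see that the integral of $\prod_jF_j(x_j,z_j)$ over $z\in X_\fh$ is unchanged when $F_1$ is replaced by $F^\flat$. By Lemma \ref{lem:equi}, we may therefore replace $\Phi_1$ by $\Psi$ on the left-hand side of the proposition. The coordinate $x_1$ is not identically zero on $W$, by non-degeneracy. So that side is
\[ \ll_L\Big(\st\int_{J_1}|\Psi|\Big)^2\ll\st\int_{J_1}|\Psi|^2. \]
Finally, fibre averaging is an orthogonal projection on $L^2(G_1/\Gamma_1)$. So Lemma \ref{lem:equi}, applied to $P_1$, gives $\st\int_{J_1}|\Psi|^2=\st\int_{J_1}\Phi_1\overline\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:true}(1)]
Take $j=1$. If $s=0$, then no relation of type $(1)$ has $\xi_1\neq0$, so $e_1\in W$. The sum over $x_1$ then factors out, and Lemma \ref{lem:rank}(2) gives $T^L_{D,N}\ll_L\Vert f_1\Vert_{U^1[N]}$. So assume $s\geq1$.

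If the theorem fails, there are $\tau>0$ and a sequence of data $N,D,f_1,\dots,f_d$ with $|T^L_{D,N}(f_1,\dots,f_d)|\geq\tau$ and $\Vert f_1\Vert_{U^{s+1}[N]}\to0$. Necessarily $N\to\infty$. We regard these sequences as nonstandard objects. Let $\delta$ be small in terms of $\tau$ and $L$, let $\eta$ be given by Lemma \ref{lem:transfer}, and let $\sigma>0$ be small in terms of all of these.

Nilsequences form a vector space. Choose a nilsequence $\phi_j$ such that $\langle f_j-\phi_j,f_j-\phi_j\rangle$ is within $\sigma^2$ of its infimum. Composing with the nearest point map onto the unit disc, we may assume that $\phi_j$ is $1$-bounded. Comparing $\phi_j$ with $\phi_j+\langle f_j-\phi_j,\psi\rangle\psi$ gives
\begin{equation}\label{eq:orth}
|\langle f_j-\phi_j,\psi\rangle|\leq\sigma\qquad\text{for every $1$-bounded nilsequence }\psi.
\end{equation}
By (N1), $\st\Vert f_j-\phi_j\Vert_{U^{m+1}[N]}$ is as small as we wish if $\sigma$ is small. So Theorem \ref{thm:main} and multilinearity give $|\st T^L_{D,N}(\phi_1,\dots,\phi_d)|\geq\tau/2$.

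Let $a$ attain the maximum in Lemma \ref{lem:transfer} for $\phi_1,\dots,\phi_d$. By Lemma \ref{lem:susp}, the function
\[ \Phi_j(t)=\sum_{x\in{}^*\Z}\phi_j(x)\chi_\eta(a_j+Nt-x) \]
is a $1$-bounded nilsequence. Moreover $\widetilde\phi_j(a_j+Nt)=1_{J_j}(t)\Phi_j(t)$ outside a set of infinitesimal measure, where $J_j=[0,1]-\st(a_j/N)$. Rescaling the integral by $N$ and applying Proposition \ref{prop:nil}, we obtain
\begin{equation}\label{eq:last}
\tau\ll_L\delta+\eta^{-d}\Big|\st\int_{J_1}\Phi_1\overline\Psi\Big|^{1/2},
\end{equation}
where $\Psi$ is $1$-bounded and has degree at most $s$. Put $\psi_u(x)=\Psi((x+u-a_1)/N)$. Then
\[ \st\int_{J_1}\Phi_1\overline\Psi=\st\int\chi_\eta(u)\,\E_{x\in[N]}\phi_1(x)\overline{\psi_u(x)}\,du. \]
This has modulus at most $|\langle\phi_1,\psi_u\rangle|$ for some $u\in\sR$. Now $\psi_u$ has degree at most $s$, so $\langle f_1,\psi_u\rangle=0$ by (N2). Hence $|\langle\phi_1,\psi_u\rangle|\leq\sigma$, by \eqref{eq:orth}. So \eqref{eq:last} gives $\tau\ll_L\delta+\eta^{-d}\sigma^{1/2}$, a contradiction.
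\end{proof}

\section{Constructions}\label{sec:constr}

In this section we prove Theorems \ref{thm:true}(2) and \ref{thm:norate}. We use two standard facts. First, if $p$ is a non-constant real polynomial and $g$ is integrable, then $\int g(x)e(Xp(x))\,dx\to0$ as $X\to\infty$. This is the Riemann--Lebesgue lemma, since the push-forward of $g\,dx$ under $p$ is absolutely continuous. The second fact follows by Weyl's criterion.

\begin{itemize}
\item[(W)] Let $p$ be a vector of real polynomials without constant terms, and let $x$ be uniform on a convex body. As $X\to\infty$, the distribution of $Xp(x)$ modulo $1$ converges to Haar measure on the group annihilated by those integer vectors $b$ with $b\cdot p\equiv0$.
\end{itemize}

\begin{Proposition}\label{prop:constr}
Suppose that $W$ contains a vector with positive coordinates, and that $L$ has a relation of degree $k$ with $\xi_1\neq0$. Then there is $c_0>0$ such that, for every $\rho>0$, there are continuous $1$-bounded $\phi_1,\dots,\phi_d:\R\to\C$ with $\Vert\phi_1\Vert_{U^k[0,1]}<\rho$ and
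\[ \prod_j\phi_j(x_j)\geq0\quad(x\in W),\qquad\int_{W\cap[0,1]^d}\prod_j\phi_j(x_j)\,dx\geq c_0. \]
\end{Proposition}

\begin{proof}
Let the relation have type $(k_1,\dots,k_r)$. Choose $\Q$-independent reals $\beta_1,\dots,\beta_q$ and rationals $\xi_{j,\mathbf a}$ with
\[ \xi_j=\sum_{\mathbf a\in[q]^r}\xi_{j,\mathbf a}\,\beta_{a_1}\otimes\dots\otimes\beta_{a_r}. \]
Define polynomials on $\R^{r\times q}$ by $Q_j(u)=\sum_{\mathbf a}\xi_{j,\mathbf a}u_{1,a_1}\cdots u_{r,a_r}$, so that $Q_1\neq0$. Choose reals $\theta_1,\dots,\theta_r$ such that the $rq$ numbers $\theta_i\beta_a$ are $\Q$-independent.

Let $\delta>0$ be small in terms of these choices. Let $\chi:(\R/\Z)^{r\times q}\to[0,1]$ be continuous and supported on $[-\delta,\delta]^{r\times q}$, with $\chi(0)=1$. For large parameters $\lambda$ and $X$, put
\[ u(t)=(X\theta_i\beta_at^{k_i}\bmod1)_{i,a},\qquad\phi_j(t)=\chi(u(t))\,e\big(\lambda Q_j(u(t))\big). \]
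Here $Q_j$ is evaluated at the representative in $[-\delta,\delta]^{r\times q}$.

\smallskip
\noindent\textbf{The phases cancel.} Let $p_{i,j,a}$ be the function $x\mapsto\beta_ax_j^{k_i}$ on $W$. Let $\mathcal M_i$ be the $\Q$-span of these functions, as $j$ and $a$ vary. Evaluation at a suitable finite set of points is injective on $\mathcal M_i$, and a tensor product of injections is injective. So \eqref{eq:rel} gives
\begin{equation}\label{eq:tensor}
\sum_{j,\mathbf a}\xi_{j,\mathbf a}\,p_{1,j,a_1}\otimes\dots\otimes p_{r,j,a_r}=0\qquad\text{in }\mathcal M_1\otimes\dots\otimes\mathcal M_r.
\end{equation}
Let $x\in W$ satisfy $\chi(u(x_j))\neq0$ for all $j$. Let $u_{i,j,a}\in[-\delta,\delta]$ represent $X\theta_ip_{i,j,a}(x)$ modulo $1$. For each $i$, fix a finite generating set for the integer linear dependences among the $p_{i,j,a}$. The numbers $u_{i,j,a}$ satisfy these modulo $1$, and hence exactly, as $\delta$ is small. So $p_{i,j,a}\mapsto u_{i,j,a}$ extends to a $\Q$-linear map $\mathcal M_i\to\R$. Applying the product of these maps to \eqref{eq:tensor} gives $\sum_jQ_j(u(x_j))=0$. Therefore
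\[ \prod_j\phi_j(x_j)=\prod_j\chi(u(x_j))\geq0\qquad(x\in W). \]
The set $W\cap[0,1]^d$ is a convex body in $W$. By (W), the average of this product over it tends, as $X\to\infty$, to the integral of a continuous non-negative function over a compact group. That function equals $1$ at the identity. So the limit is positive, and it does not depend on $\lambda$.

\smallskip
\noindent\textbf{The function $\phi_1$ is uniform.} Let $Y$ be the rational subspace of those $(y_\omega)_{\omega\in\{0,1\}^k}\in(\R^{r\times q})^{2^k}$ in which each entry $y_{\omega,i,a}$ is a polynomial in $\omega$ of degree at most $k_i$. Such polynomials are spanned by the functions $\omega\mapsto(t+\omega\cdot h)^{k_i}$, and the $\theta_i\beta_a$ are $\Q$-independent. So (W) shows that $(u(t+\omega\cdot h))_\omega$ equidistributes, as $X\to\infty$, in the image of $Y$ modulo $1$. Since $\delta$ is small, the points of this image in $[-\delta,\delta]^{2^krq}$ lie in $Y$ itself. Hence $\lim_{X\to\infty}\Vert\phi_1\Vert_{U^k[0,1]}^{2^k}$ is a constant multiple of
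\begin{equation}\label{eq:osc}
\int_{Y\cap[-\delta,\delta]^{2^krq}}\Big(\prod_\omega\chi(y_\omega)\Big)e\Big(\lambda\sum_\omega(-1)^{|\omega|}Q_1(y_\omega)\Big)\,dy.
\end{equation}
The phase is a non-constant polynomial on $Y$. To see this, choose $z$ with $Q_1(z)\neq0$, partition $[k]$ into sets $I_i$ of sizes $k_i$, and take $y_{\omega,i,a}=z_{i,a}\prod_{l\in I_i}\omega_l$. Then $Q_1(y_\omega)=Q_1(z)\omega_1\cdots\omega_k$, so the alternating sum is $\pm Q_1(z)$, whereas it vanishes at $y=0$. Thus \eqref{eq:osc} tends to $0$ as $\lambda\to\infty$. It remains to choose first $\lambda$ and then $X$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:true}(2)]
Take $j=1$. Apply Proposition \ref{prop:constr} with $k=s_1(L)\geq s+1$, and put $f_i(x)=\phi_i(x/N)$. For large $N$ we have $\Vert f_1\Vert_{U^{s+1}[N]}\ll\Vert f_1\Vert_{U^k[N]}<\rho$.

There is $R=R(L,\eps)$ such that every point of $W$ is within $R$ of an integer solution of $\Vert Lx\Vert_\infty\leq\eps$. Indeed, the closure of $W$ in $\R^d/\Z^d$ is compact, so it is covered by finitely many translates, by elements of $W$, of any given neighbourhood of $0$.

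Conversely, each solution $x\in[N]^d$ is within $O_{L,\eps}(1)$ of its orthogonal projection $x'\in W$. So $\prod_if_i(x_i)=\prod_i\phi_i(x_i'/N)+o(1)$ as $N\to\infty$. These main terms are non-negative, and there are $O_{L,\eps}(N^n)$ solutions. Comparison with a Riemann sum gives $\liminf_N\operatorname{Re}T^L_{D,N}(f_1,\dots,f_d)\gg_{L,\eps}c_0$. This bound is independent of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norate}]
For continuous $1$-bounded $\phi_1,\dots,\phi_6$ on $[0,1]$, extended by zero, put
\[ I_\theta(\phi)=\int_{\R^3}\prod_{i=1}^3\phi_i(x_i)\,\phi_{i+3}\big(x_i+\theta(x_1+x_2+x_3)\big)\,dx. \]
This is continuous in $\theta>0$. If $\theta$ is irrational, then for each $(x_1,x_2,x_3)\in[N]^3$ there are exactly eight integer solutions $(x_4,x_5,x_6)$ of \eqref{eq:six}. So in that case, with $f_i(x)=\phi_i(x/N)$, we have $T^L_{[-1,1]^3,N}(f_1,\dots,f_6)\to8I_\theta(\phi)$.

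Let $\mathcal U_M$ be the set of $\theta>0$ for which there are $\phi$ and $\rho\in(0,1]$ with $\Vert\phi_1\Vert_{U^2[0,1]}<\rho$ and $|I_\theta(\phi)|>M\kappa(\rho)$. This set is open. By Proposition \ref{prop:constr} and the computation in Appendix \ref{app:alg}, it contains every $\theta$ for which $\zeta=1+3\theta$ is conjugate to $\zeta^{-1}$. Such $\zeta$ are dense in $(1,\infty)$, since they include $(t+\sqrt2)/(t-\sqrt2)$ for all rational $t>\sqrt2$. By Baire's theorem, $\bigcap_{M\geq1}\mathcal U_M$ contains a transcendental $\theta$. For this $\theta$ the proposed bound fails whatever the implied constant, while $U^2$ gives control by Corollary \ref{cor:six}.
\end{proof}

\appendix

\section{Nilsequences}\label{app:nil}

Fix a non-principal ultrafilter on $\mathbb N$, and let $\sR$ be the corresponding ultrapower of $\R$. Write $\cO$ for its ring of bounded elements and $\st$ for the standard part. Sequences of integers, sets and functions define nonstandard objects, and sums and integrals of these are taken term by term. For bounded functions on $[N]$, put $\langle f,g\rangle=\st\E_{x\in[N]}f(x)\overline{g(x)}$.

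Let $G$ be a standard connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Let $\fg$ be the $\Q$-span of $\log\Gamma$. A \emph{nilsequence} is a function on $\sR$ of the form
\[ t\mapsto F(\exp(P(t))\Gamma),\qquad P\in\fg\otimes\sR[t], \]
where $F:G/\Gamma\to\C$ is standard and continuous. We call it $1$-bounded if $F$ is. It has \emph{degree at most $s$} if there is a filtration $\fg=\ff_0=\ff_1\supset\dots\supset\ff_{s+1}=0$, with $[\ff_k,\ff_{k'}]\subset\ff_{k+k'}$, such that the coefficient of $t^k$ in $P$ lies in $\ff_k\otimes\sR$. Every polynomial $P$, in any number of variables, is adapted in this way to some filtration: one repeats the terms of the lower central series. A substitution $t\mapsto at+b$ with $a,b\in\sR$ does not increase the degree.

On ${}^*\Z$ these are the usual polynomial nilsequences of bounded complexity, except that $F$ is continuous rather than Lipschitz. This makes no difference, by uniform approximation and the Arzel\`a--Ascoli theorem. We quote three results, in ultralimit form.

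\begin{itemize}
\item[(N1)] \emph{The inverse theorem} \cite[Theorem 1.3]{GTZ12}. For $k\geq1$ and $\tau>0$ there is $\sigma>0$ with the following property. If $|f|\leq2$ and $\st\Vert f\Vert_{U^{k+1}[N]}\geq\tau$, then $|\langle f,\psi\rangle|>\sigma$ for some $1$-bounded nilsequence $\psi$.
\item[(N2)] \emph{Its converse} \cite[Proposition 1.4]{GTZ11}. If $|f|\leq1$ and $\st\Vert f\Vert_{U^{s+1}[N]}=0$, then $\langle f,\psi\rangle=0$ for every nilsequence $\psi$ of degree at most $s$.
\item[(N3)] \emph{The quantitative Leibman theorem} \cite[Theorem 8.6]{GT12a}, in the case of equal sides proved in the erratum. Let $M$ be an unbounded integer and let $P\in\fg\otimes\sR[k_1,\dots,k_r]$. Suppose that $\st\E_{k\in[M]^r}F(\exp(P(k))\Gamma)\neq\int_{G/\Gamma}F$ for some continuous $F$. Then there is a non-zero Lie algebra homomorphism $\alpha:\fg\to\Q$ such that $\alpha(P(k))=\sum_\beta p_\beta\binom k\beta$ with $\dist(p_\beta,{}^*\Z)=O(M^{-|\beta|})$ for all $\beta\neq0$.
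\end{itemize}

The following suspension is a variant of the lifting construction of \cite[Appendix C]{GTZ12}.

\begin{Lemma}\label{lem:susp}
If $\phi$ is a $1$-bounded nilsequence and $0<\eta<\frac12$ is standard, then the function $t\mapsto\sum_{x\in{}^*\Z}\phi(x)\chi_\eta(t-x)$ is a $1$-bounded nilsequence.
\end{Lemma}

\begin{proof}
Let $\phi(t)=F(g(t)\Gamma)$, with $g$ adapted to a filtration $(\ff_k)$. Let $\mathcal P$ be the group of standard polynomial maps $\R\to G$ adapted to this filtration. It is connected, simply connected and nilpotent. The Taylor expansion $p(t)=\prod_kp_k^{\binom tk}$ shows that $\Gamma_{\mathcal P}=\{p:p(\Z)\subset\Gamma\}$ is a lattice in it. Translations act unipotently on $\mathcal P$. So $\mathcal P\rtimes\R$, with $(p,u)(p',u')=(p\cdot p'(\cdot+u),u+u')$, is nilpotent and has the lattice $\Gamma_{\mathcal P}\rtimes\Z$. The function
\[ F^*(p,u)=\sum_{x\in\Z}\chi_\eta(u-x)F(p(x-u)\Gamma) \]
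is continuous, $1$-bounded and right invariant under this lattice. Its value at the polynomial map $t\mapsto(1,t)(g,0)=(g(\cdot+t),t)$ is the required function.
\end{proof}

\section{Computing relations}\label{app:alg}

We begin with two observations. Write $W^k$ for the real span of the coordinatewise products of $k$ vectors in $W$.

First, $W^k$ is spanned by $k$-th powers, by polarisation. So \eqref{eq:rel} is equivalent to
\begin{equation}\label{eq:rel2}
\sum_j\xi_j\cdot(v^{(1)}_j\otimes\dots\otimes v^{(r)}_j)=0\qquad\text{for all }v^{(i)}\in W^{k_i},
\end{equation}
and it is enough to check this on real bases of the $W^{k_i}$. Suppose that there is an $s$-frame at $j$, and that $\sum k_i\geq s+1$. Take the $v^{(i)}$ to be products of frame vectors, using each frame vector at least once. Then \eqref{eq:rel2} reads $\xi_j=0$. Hence $s_j(L)\leq s$, and in particular $s_j(L)\leq m$.

Second, suppose the entries of $L$ lie in a field $K\subset\R$. Then each $W^k$ has a basis in $K^d$, so \eqref{eq:rel2} is a finite linear system over $K^{\otimes r}$. Since $R_r$ is a free $K^{\otimes r}$-module, there is a solution with $\xi_j\neq0$ in $R_r$ if and only if there is one in $K^{\otimes r}$.

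\begin{proof}[Proof of Proposition \ref{prop:compute}]
(1) The ring $K^{\otimes r}\otimes\C$ is a product of copies of $\C$, indexed by the tuples $(\sigma_1,\dots,\sigma_r)$. So a relation of type $(k_1,\dots,k_r)$ with $\xi_j\neq0$ exists if and only if $e_j\notin W_{\sigma_1}^{k_1}\cdots W_{\sigma_r}^{k_r}$ for some tuple. The type $(1,\dots,1)$ shows that the stated condition is necessary. It is also sufficient. Indeed each $W_\sigma$ contains a vector with non-zero $j$-th coordinate, so a product containing $e_j$ still contains it after multiplication by $W_\sigma$.

(2) Parametrise $W$ by forms $\psi_1,\dots,\psi_d$ in $n$ variables. The $k$-th powers of linear forms span a space of dimension $D_k=\binom{n+k-1}k$. Since $L$ is generic, any $\min(d,D_k)$ of the $\psi_i^k$ are independent. If $D_k<d$, there is therefore a relation of type $(k)$ with $\xi_j\neq0$.

If $D_k\geq d$, then $W^k=\R^d$. Let $K$ be the field generated by the entries of $L$, and consider any type of degree $k$. The system \eqref{eq:rel2} has a $d$-by-$d$ minor with non-zero image under the multiplication map $K^{\otimes r}\to K$. The ring $K^{\otimes r}$ is an integral domain, being a localisation of a polynomial ring. So the system has only the zero solution.
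\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:six}]
Here $W$ is the graph of the $3$-by-$3$ matrix $I+\theta J$, where $J$ has all entries $1$, and $W$ contains positive vectors. Up to sign, the minors of $I+\theta J$ are $\theta$, $1+\theta$, $1+2\theta$ and $1+3\theta$. None vanishes, so any three coordinates on $W$ are independent, and $L$ is non-degenerate. Splitting the five indices other than $j$ into groups of sizes $2$, $2$ and $1$ gives a $2$-frame at $j$. Hence $s_j(L)\leq2$.

Let $(a_1,a_2,a_3,b_1,b_2,b_3)$ be a relation of type $(1,1)$. Put $\theta'=\theta\otimes1$, $\theta''=1\otimes\theta$ and $B=b_1+b_2+b_3$. On the natural basis of $W$, \eqref{eq:rel2} reads
\[ \delta_{ik}(a_i+b_i)+b_i\theta''+b_k\theta'+B\theta'\theta''=0\qquad(1\leq i,k\leq3). \]
Since $\theta''$ is a unit, the equations with $i\neq k$ force the $b_i$ to have a common value $b$. The system then reduces to
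\[ b\,(\zeta\otimes\zeta-1)=0,\qquad a_1=a_2=a_3=-b. \]
The same computation in $\R$ shows that a relation of type $(2)$ has $b(\zeta^2-1)=0$, and so is zero.

Thus $s_j(L)=2$ if $\zeta\otimes\zeta-1$ is a zero divisor in $\Q(\zeta)\otimes\Q(\zeta)$, and $s_j(L)\leq1$ otherwise. If $\zeta$ is transcendental, this ring is a domain and the element is non-zero. If $\zeta$ is algebraic, the element is a zero divisor exactly when two conjugates of $\zeta$ have product $1$, that is, when $\zeta^{-1}$ is a conjugate of $\zeta$. The corollary now follows from Theorem \ref{thm:true}.
\end{proof}

\end{document}
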